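\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[all]{xy}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{org}{Organization}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\oH}{\overline{\mathbf{H}}}
\newcommand{\sut}[1]{\mathbf{\Gamma}_{#1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\cpb}{\overline{\mathbb{CP}}{}^2}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\cok}{coker}
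\DeclareMathOperator{\cone}{Cone}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\pr}{Proj}

\begin{document}

\title[Zero surgery, arbitrary knots, and cobordism maps]{The instanton surgery formula: zero surgery, arbitrary knots, and cobordism maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li and Ye expressed the framed instanton homology of an integral surgery on a rationally null-homologous knot as the homology of a mapping cone, provided that the slope is not the rational longitude. We remove both hypotheses. For a null-homologous knot in any closed $3$-manifold we prove more. One pair of maps $v,h$ computes every integral surgery, the zero surgery included, both for the trivial bundle and for the bundle dual to the meridian. Moreover, the natural maps into and out of the cone are the components of the $2$-handle cobordism maps. This proves a conjecture of Li and Ye, without its assumptions on the first Betti number and on the slope. It also extends their exact triangle for two surgeries at distance $k$ to all integral slopes and all $k\ge1$.
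\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Kronheimer and Mrowka \cite{KM11} attached to a closed $3$-manifold $Y$ its framed instanton homology $I^\sharp(Y)$, a gauge-theoretic counterpart of $\widehat{HF}(Y)$. In Heegaard Floer theory, the integral surgery formula of Ozsv\'ath and Szab\'o \cite{OS} describes the homology of a surgery as that of a mapping cone, and it also locates the cobordism maps inside the cone. Li and Ye \cite{LY1} proved an instanton version of the first statement, for rationally null-homologous knots and slopes other than the rational longitude. They conjectured a version of the second. In this paper we remove the two restrictions and prove the conjecture. Floer homology always has complex coefficients.

We begin by recalling their result. Suppose $K\subset Y$ is a null-homologous knot with meridian $\mu$, and $S$ is a Seifert surface of minimal genus $g$. Let $\sut{\mu}$ be the sutured instanton homology of $-(Y\backslash N(K))$ with two meridional sutures. It is graded by $S$, and it carries two differentials $d_+$ and $d_-$, which respectively raise and lower the grading \cite{LYlarge}. Put $B^\pm=(\sut\mu,d_\pm)$. The bent complex $A_s$ is the space $\sut\mu$ with the differential that equals $d_+$ in gradings above $s$, $d_++d_-$ in grading $s$, and $d_-$ in gradings below $s$. The projections onto the gradings $\ge s$ and $\le s$ are chain maps
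\[\pi^{+,s}:A_s\to B^+\quad\text{and}\quad\pi^{-,s}:A_s\to B^-.\]
We use the same symbols for the maps on homology. By \cite[Theorem 1.1]{LY1}, for each $m\ne0$ there is an isomorphism $\Xi_m:\bigoplus_sH(B^+)\to\bigoplus_sH(B^-)$, shifting $s$ by $m$, such that
\[I^\sharp(-Y_{-m}(K))\cong H\Big(\cone\big(\pi^-+\Xi_m\circ\pi^+:\bigoplus_sH(A_s)\to\bigoplus_sH(B^-)\big)\Big).\]
Maps in sutured instanton theory are defined only up to scalars. The cone is insensitive to these scalars when $m\ne0$, but not when $m=0$, and this is why the zero surgery is missing.

Our formula involves the cobordism maps, so we need some more notation. For $\ep\in\Z_2$ write
\[\bY=I^\sharp(-Y),\qquad \bY^\ep_m=I^\sharp(-Y_{-m}(K),\ep\mu),\qquad\bY_m=\bY_m^0,\]
where $\ep\mu$ is dual to the second Stiefel--Whitney class of the bundle. Let
\[W_m:-Y_{-m}(K)\to-Y\quad\text{and}\quad W'_m:-Y\to-Y_{-m}(K)\]
be the $2$-handle cobordisms. When $\ep=1$, they carry the bundle dual to the disk in the handle bounded by the core of the surgery torus. Let $W$ be either cobordism and let $\bar S\subset W$ be the capped Seifert surface. We show in Proposition \ref{prop: expansion} that the Donaldson series of $W$ in the direction of $\bar S$ is a finite sum
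\begin{equation}\label{eq: expansion}
e^{(\bar S\cdot\bar S)t^2/2}\sum_{s\in\Z}P_s(t)\,e^{(2s-m)t},
\end{equation}
where the $P_s$ are polynomials whose coefficients are linear maps. Define
\[I^\sharp(W,\ep,[s])=P_s(0).\]
We omit $\ep$ when it is zero. These maps are defined up to one common sign, and their sum is the cobordism map. When $b_1(Y)=0$, they are the components along basic classes constructed by Baldwin and Sivek \cite{BSL}.

\begin{thm}[Integral surgery formula]\label{thm: main}
Suppose $K$ is a null-homologous knot in a closed $3$-manifold $Y$. There exist isomorphisms $\theta^\pm:H(B^\pm)\to\bY$ such that the maps $v_s=\theta^-\circ\pi^{-,s}$ and $h_s=\theta^+\circ\pi^{+,s}$ have the following properties.
\begin{enumerate}
\item For every $m\in\Z$ and $\ep\in\Z_2$, there is an exact triangle
\[\xymatrix{\bigoplus_{s\in\Z}H(A_s)\ar[rr]^{D}&&\bigoplus_{s\in\Z}I^\sharp(-Y)\ar[dl]^{\cQ}\\&I^\sharp(-Y_{-m}(K),\ep\mu)\ar[ul]^{\rho}&}\]
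where $D(z)_s=v_s(z_s)-(-1)^\ep h_{s-m}(z_{s-m})$, and $\cQ$ equals $I^\sharp(W'_m,\ep,[s])$ on the $s$-th summand. In particular, $\bY_m^\ep\cong H(\cone(D))$.
\item The components $\rho_s$ of $\rho$ satisfy
\[v_s\circ\rho_s=I^\sharp(W_m,\ep,[s])\quad\text{and}\quad h_s\circ\rho_s=(-1)^\ep I^\sharp(W_m,\ep,[s+m]).\]
\item For every $s\in\Z$, the generalized $2s$-eigenspace of the surface operator $\bmu(\bar S)$ on $I^\sharp(-Y_0(K))$ is isomorphic to $H(\cone(v_s-h_s))$.
\end{enumerate}
\end{thm}

The next corollary was conjectured in \cite[Conjecture 1.7]{LY1} under the assumptions $b_1(Y)=0$ and $m\ge2g+1$. Part (2) of the theorem is its extension to all $m$.

\begin{cor}\label{cor: conjecture}
Suppose $K\subset Y$ is null-homologous and $m\ge\max(1,2g-1)$. Then there is an isomorphism
\[\bigoplus_{s=\lfloor\frac{1-m}2\rfloor}^{\lfloor\frac{m-1}2\rfloor}H(A_s)\cong I^\sharp(-Y_{-m}(K))\]
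whose restriction to each summand makes the following diagrams commute.
\[\xymatrix{H(A_s)\ar@{^{(}->}[r]\ar[d]_{\pi^{-,s}}&I^\sharp(-Y_{-m}(K))\ar[d]^{I^\sharp(W_m,[s])}\\H(B^-)\ar[r]^{\theta^-}&I^\sharp(-Y)}
\qquad
\xymatrix{H(A_s)\ar@{^{(}->}[r]\ar[d]_{\pi^{+,s}}&I^\sharp(-Y_{-m}(K))\ar[d]^{I^\sharp(W_m,[s+m])}\\H(B^+)\ar[r]^{\theta^+}&I^\sharp(-Y)}\]
\end{cor}

\begin{rem}
Thus $v_s$ and $h_s$ can be read from the cobordism map of a single large surgery, and no undetermined scalar is left in the formula for $m=0$. Previously, Li and Ye \cite{LY2} had computed the summands $s\ne0$ of the zero surgery for knots in $S^3$.
\end{rem}

The exact triangle of \cite[Corollary 1.5]{LY1} requires $m\neq0$ and large $k$, and its maps are not described by cobordisms. We obtain it in the whole range.

\begin{cor}[Generalized surgery exact triangle]\label{cor: triangle}
Suppose $K\subset Y$ is null-homologous. For all $m\in\Z$ and $k\ge1$ there is an exact triangle
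\[\xymatrix{I^\sharp(-Y_{-m-k}(K))\ar[rr]^{\Psi}&&\bigoplus_{j=0}^{k-1}I^\sharp(-Y)\ar[dl]\\&I^\sharp(-Y_{-m}(K))\ar[ul]&}\]
in which the $j$-th component of $\Psi$ is $\sum_{l\in\Z}(-1)^lI^\sharp(W_{m+k},[j+lk])$.
\end{cor}

Now let $K\subset Y$ be any framed knot. There may be no Seifert surface, but the differentials $d_\pm=\sum_{r\ge1}d_{r,\pm}$ are still defined (Section \ref{subsec: sutured}). In place of the bent complexes we use
\[\mathcal A=\Big(\sut\mu\otimes\C[U,V]/(UV),\ \sum_{r\ge1}(U^rd_{r,+}+V^rd_{r,-})\Big),\qquad\mathcal B^+=\mathcal A[U^{-1}],\qquad\mathcal B^-=\mathcal A[V^{-1}],\]
with the localization maps $\pi^\pm:\mathcal A\to\mathcal B^\pm$. For a null-homologous knot, these are the direct sums over $s$ of the complexes and maps above.

\begin{thm}\label{thm: arbitrary}
Suppose $K$ is any framed knot in a closed $3$-manifold $Y$. There exist a finite-dimensional space $\cT$ and an isomorphism $\Xi:H(\mathcal B^+)\to H(\mathcal B^-)$ with $\Xi\circ U=V^{-1}\circ\Xi$, such that for every $m\in\Z$,
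\[I^\sharp(-Y_{-m}(K))\cong\cT\oplus H\Big(\cone\big(\pi^--V^m\circ\Xi\circ\pi^+:H(\mathcal A)\to H(\mathcal B^-)\big)\Big).\]
If $K$ is rationally null-homologous, then $\cT=0$ and $\Xi$ is homogeneous.
\end{thm}

The space $\cT$ is the torsion submodule of a direct limit of sutured instanton homologies (Section \ref{subsec: cone}). It cannot be dropped: for $S^1\times\{\mathrm{pt}\}\subset S^1\times S^2$ we have $\sut\mu=0$, while every integral surgery is $S^3$. A Heegaard Floer surgery formula for arbitrary knots is due to Zemke \cite{Zem}.

\begin{rem}
For knots in $S^3$, the dimensions of the framed instanton homology of surgeries obey the formulae of Baldwin and Sivek \cite{BSC1,BSC2}, which Li and Ye \cite{LY3} extended to all fields. The recent preprint \cite{Iso} compares sutured instanton homology with sutured Floer homology. Its Theorem 3.2 concerns sutured manifolds with vanishing second homology, a condition that excludes punctured zero surgeries. We use none of these dimension results.
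\end{rem}

\begin{rem}
We identify the cobordism maps only for null-homologous knots. Also, as in \cite{LY1}, the isomorphism between $H(B^+)$ and $H(B^-)$ is part of the input, and we do not claim that $d_\pm$ determine it. In particular, we do not settle the question from \cite{LY3} of whether every knot in $S^3$ with $\nu^\sharp=0$ is W-shaped.
\end{rem}

The proof has three steps. First, the two bypass maps make the sutured homologies of the knot exterior into a graded module over $\C[x,y]$, and the \v Cech complex of this module on $\mathbb P^1$ gives Theorem \ref{thm: arbitrary}. This replaces the octahedral argument of \cite{LY1}. The localizations involved are Li's direct limits \cite{Li}, and the point of view was suggested by immersed curves \cite{HRW} and by mirror symmetry for the punctured torus \cite{LP}. Second, we factor the Donaldson series of $W_n$ through a sutured homology. The factorization holds up to a power series that does not depend on the knot, and the unknot shows that this series is constant. Third, we lower the surgery coefficient one unit at a time, using Floer's exact triangle and the blow-up formula. The idea of combining these two tools inductively is due to Baldwin and Sivek \cite[Section 7]{BSL}. The last step uses no sutured maps, so no new scalars appear when it reaches $m=0$.

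\begin{org}
Section \ref{sec: setup} collects the results that we quote, together with some algebraic lemmas. Section \ref{sec: formula} derives parts (1) and (2) of Theorem \ref{thm: main}, and both corollaries, from three propositions. Section \ref{sec: arbitrary} proves Theorem \ref{thm: arbitrary} and is independent of Section \ref{sec: formula}. The first two propositions are proved in Section \ref{sec: traces}. The third, and part (3) of Theorem \ref{thm: main}, are proved in Section \ref{sec: last}.
\end{org}

\section{Basic setup}\label{sec: setup}

\subsection{Conventions}
Manifolds are smooth and oriented, and $Y$ is closed and connected. For a knot $K\subset Y$ with framing $\lambda$, put
\[M=-(Y\backslash N(K))\quad\text{and}\quad\beta_m=\lambda-m\mu.\]
The Dehn filling $M(\mu)$ is $-Y$, and $M(\beta_m)=-Y_{-m}(K)$ is the $m$-surgery on $K\subset-Y$. A null-homologous knot always has the Seifert framing. If the exterior is reducible, Seifert surfaces are taken in the prime summand that contains the boundary.

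We write $f\doteq f'$ if two linear maps differ by a non-zero scalar. For a linear map $f$, put
\[\|f\|=\dim\ker f+\dim\cok f=\dim H(\cone(f)),\qquad\ind f=\dim\ker f-\dim\cok f.\]

For an admissible pair $(Z,\omega)$, let $I(Z)_\omega$ denote the generalized $2$-eigenspace of $\bmu(\mathrm{pt})$ on instanton homology. For a connected surface $R\subset Z$ of positive genus, $I(Z|R)_\omega$ is the generalized $(2g(R)-2)$-eigenspace of $\bmu(R)$ on $I(Z)_\omega$. All eigenvalues of $\bmu(R)$ on $I(Z)_\omega$ are even integers of absolute value at most $2g(R)-2$ \cite[Corollary 7.2 and Proposition 7.5]{KM10}. As in \cite{BSL}, we take $I^\sharp(Y,\omega)=I(Y\#T^3)_{\omega\cup S^1}$.

\subsection{Sutured instanton homology}\label{subsec: sutured}
Let $\Gamma_n$ consist of two oppositely oriented curves parallel to $\beta_n$, and put $\sut n=\underline{\rm SHI}(M,-\Gamma_n)$. We abbreviate the bypass maps of \cite{LY1} as
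\[x=\psi^n_{+,n+1},\qquad y=\psi^n_{-,n+1},\qquad a_\pm=\psi^n_{\pm,\mu},\qquad b_\pm=\psi^\mu_{\pm,n},\]
and we write $F:\sut n\to\bY$ for the map of the contact $2$-handle attached along $\mu$. The index $n$ will be clear from the context.

\begin{lem}[{\cite[Section 2.2]{LY1}}]\label{lem: facts}
The following hold for any framed knot $K\subset Y$.
\begin{enumerate}
\item There are exact triangles
\[\sut n\xrightarrow{x}\sut{n+1}\xrightarrow{a_+}\sut\mu\xrightarrow{b_+}\sut n\quad\text{and}\quad\sut n\xrightarrow{y}\sut{n+1}\xrightarrow{a_-}\sut\mu\xrightarrow{b_-}\sut n.\]
\item We have $xy\doteq yx$, $a_+y\doteq a_+$, $yb_+\doteq b_+$, $a_-x\doteq a_-$, $xb_-\doteq b_-$, and $Fx\doteq F\doteq Fy$.
\item For each $m\in\Z$ there are a scalar $c_m\ne0$ and an exact triangle
\[\bY_m\xrightarrow{G}\sut{m+1}\xrightarrow{a_+-c_ma_-}\sut\mu\longrightarrow\bY_m.\]
\item If $[K]$ has finite order $d$ in $H_1(Y)$, a rational Seifert surface grades $\sut n$ and $\sut\mu$. The bypass maps are homogeneous, and $x$ and $y$ have degrees $-d/2$ and $d/2$.
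\item Suppose $K$ is null-homologous. Then $\sut\mu$ is supported in $[-g,g]\cap\Z$, and $\sut{n+1}$ is graded by $\Z+n/2$. In (1), $a_\pm$ has degree $\mp n/2$ and $b_\pm$ has degree $\pm(n+1)/2$. For large $n$, the summand $(\sut{n+1},i)$ vanishes if $|i|>n/2+g$, and $F$ maps it isomorphically onto $\bY$ if $|i|\le n/2-g$.
\end{enumerate}
\end{lem}

These are Lemmas 2.5, 2.6, 2.11, 2.12, 2.16 and 2.18--2.20 of \cite{LY1}, with Remark 2.8 there for knots of infinite order. Part (3) is Lemmas 2.16 and 2.20 applied to the dual knot in $Y_{-m}(K)$, for which the pair $a_\pm:\sut{m+1}\to\sut\mu$ plays the role of the pair $x,y$. The bypass triangle is due to Baldwin and Sivek \cite{BSK}; see \cite{LY3} for a correction concerning bundles. The exterior need not be irreducible, since a closed summand merely tensors all groups and maps with its framed instanton homology.

We recall how $F$ and $G$ are defined (\cite[Section 3.3]{BSI} and \cite[proof of Lemma 2.16]{LY1}). A closure for $\sut{n+1}$ has the form $\bar M=M\cup C$, where the \textbf{cap} $C$ contains the distinguished surface $R$ and the curves $\omega$ that specify the bundle. Thus $\sut{n+1}=I(\bar M|R)_\omega$. Surgery in $\bar M$ along $\mu$ or $\beta_n$, with the framing given by $\partial M$, yields a closure of the punctured filling. The maps $F$ and $G$ are induced by the $2$-handle cobordisms
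\begin{equation}\label{eq: FG}
\bar M\to M(\mu)\#C(\mu)\quad\text{and}\quad M(\beta_n)\#C(\beta_n)\to\bar M,
\end{equation}
with the bundle dual to $\omega\times I$.

We also recall the differentials of \cite[Section 3.4]{LYlarge}. The first triangles in Lemma \ref{lem: facts}(1), taken for all $n$, form an unrolled exact couple. The boundaries and cycles of its spectral sequence are the subspaces
\[\mathsf B_r=a_+(\ker x^r)\quad\text{and}\quad\mathsf Z_r=b_+^{-1}(\im x^r)\]
of $\sut\mu$, which are independent of $n$. An inner product, for which distinct gradings are orthogonal when $\sut\mu$ is graded, gives splittings
\[\mathsf B_r=\mathsf B_{r-1}\oplus\mathsf B'_r,\qquad\mathsf Z_{r-1}=\mathsf Z_r\oplus\mathsf Z'_r,\qquad\mathsf Z_\infty=\mathsf B_\infty\oplus\mathsf E.\]
The $r$-th differential of the spectral sequence is then an isomorphism $\mathsf Z'_r\to\mathsf B'_r$, and $d_{r,+}$ is its extension by zero to $\sut\mu=\mathsf E\oplus\bigoplus_r(\mathsf B'_r\oplus\mathsf Z_r')$. The second triangles give $d_{r,-}$. For a null-homologous knot, $d_{r,\pm}$ has degree $\pm r$. Our arguments apply to any choice of the inner product and of the scalars in $d_{r,\pm}$.

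\subsection{Choosing representatives}\label{subsec: scalars}
Choose representatives of all the maps $x$, and of the map $y$ on one space $\sut{n_0}$. Moving away from $n_0$ in both directions, choose the other maps $y$ so that $xy=yx$. Treating each of the families $a_\pm,b_\pm$ in the same way, we arrange
\begin{equation}\label{eq: relations}
xy=yx,\qquad a_+y=a_+,\qquad yb_+=b_+,\qquad a_-x=a_-,\qquad xb_-=b_-.
\end{equation}
When $K$ is null-homologous, we can also arrange
\begin{equation}\label{eq: F}
Fx=Fy=F.
\end{equation}
Indeed, we may assume $\bY\ne0$ and take $n_0$ so large that $F\ne0$ on $\sut n$ for all $n\ge n_0$. Choose the maps $F$ so that $Fx=F$, and choose $y$ on $\sut{n_0}$ so that $Fy=F$. If $Fy=cF$ on $\sut{n+1}$, then on $\sut n$ we have $Fy=Fxy=Fyx=cF$. This proves $Fy=F$ by induction, both downwards and upwards from $n_0$.

\subsection{Cobordism maps}\label{subsec: cobordisms}
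Let $(X,\nu)$ be a cobordism of admissible pairs and let $\Sigma\in H_2(X)$. Inserting powers of $\bmu(\Sigma)$ gives a formal power series of linear maps $I(X,\nu;e^{t\Sigma})$, the Donaldson series \cite[Section 2]{BSL}. We normalize it as
\[\sD(X,\nu;\Sigma)=e^{-(\Sigma\cdot\Sigma)t^2/2}\,I(X,\nu;e^{t\Sigma}).\]
It is defined up to one overall sign, and it is unchanged if $\nu$ changes by a mod $2$ boundary (\textit{cf.} \cite[Section 2]{LY3}). It is multiplicative when cobordisms are composed and classes are added, and turning a cobordism around transposes it. For $I^\sharp$, we first sum the cobordism with $T^3\times I$ along an arc. All our cobordisms consist of $2$-handles attached away from a basepoint, and we always use the product arc. The sum of two cobordisms along such arcs is denoted by $\natural$.

We need the following form of Floer's excision theorem.

\begin{lem}\label{lem: kunneth}
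Suppose $Z$ contains a torus $\mathbb T$ that meets $\omega$ transversely in one point. There are isomorphisms
\[I^\sharp(Y,\omega')\otimes I(Z)_\omega\cong I(Y\#Z)_{\omega'\cup\omega}\]
with the following property. Let $(W,\nu')$ and $(L,\nu)$ be $2$-handle cobordisms starting at $Y$ and $Z$, where $(L,\nu)$ is a product near $\mathbb T$ and near a path from $\mathbb T$ to the basepoint. Then for $\Sigma'\in H_2(W)$ and $\Sigma\in H_2(L)$,
\[\sD(W\natural L,\nu'\cup\nu;\Sigma'+\Sigma)=\pm\sD(W,\nu';\Sigma')\otimes\sD(L,\nu;\Sigma).\]
In particular, the isomorphisms restrict to $I^\sharp(Y,\omega')\otimes I(Z|R)_\omega\cong I(Y\#Z|R)_{\omega'\cup\omega}$ for $R\subset Z$.
\end{lem}
\begin{proof}
Remove $D^2\times\mathbb T$ from the interior of $Z\times I$, and sum the result with $Y\times I$ along an arc from the new boundary $T^3$ to the outgoing end. This is the excision cobordism from $(Y\#T^3)\sqcup Z$ to $Y\#Z$, and it induces an isomorphism (\cite{BD} and \cite[Theorem 7.7]{KM10}). Whether we attach the handles before or after it, we obtain $L\backslash(D^2\times\mathbb T)$ summed with $W$ along an arc. The two copies of $\Sigma$ in this manifold have the same image in $H_2(L)$, so they differ by a class from $H_2(T^3)$.

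It remains to see that $H_2(T^3)$ acts by zero on $I^\sharp(Y,\omega')$. This group is spanned by tori $\mathbb T'$ that meet $S^1$ once. The operator $\bmu(\mathbb T')$ can be computed by inserting $\mathbb T'$ into the relative invariant of $D^2\times\mathbb T'$. The result is zero, because $\bmu(\mathbb T')$ has degree $-2$, while the instanton homology of $T^3$ lies in two degrees that differ by $4$. The last assertion follows by taking product cobordisms.
\end{proof}

Let $E$ be the exceptional sphere in $(S^3\times I)\#\cpb$. By the blow-up formula \cite{FS}, in the form given in \cite[Section 1.2]{BSL}, the series $\sD((S^3\times I)\#\cpb,\ep E;E)$ equals $\pm\tau_\ep$, where
\[\tau_0=\cosh t\quad\text{and}\quad\tau_1=\sinh t.\]
By Lemma \ref{lem: kunneth}, the same holds with any $Y$ in place of $S^3$.

Let $\alpha,\beta$ be slopes at distance one on the torus boundary of a $3$-manifold $N$. The $2$-handle cobordism from $N(\alpha)$ to $N(\beta)$ is the \textbf{trace}
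\[W(\alpha,\beta)=(N\times I)\cup B^4,\]
where $\partial N\times I$ is glued to a thickened Heegaard torus in $\partial B^4$. Fix a bundle on $N$, dual to curves in its interior, and add $\ep_\alpha\in\Z_2$ times the core of the filling in $N(\alpha)$. On the trace we use the product bundle over $N\times I$ and any mod $2$ chain in $B^4$ bounded by the chosen cores. Since $H_2(B^4;\Z_2)=0$, the choice is immaterial.

If $(\alpha,\beta,\gamma)$ is a surgery triad and $\ep_\alpha+\ep_\beta+\ep_\gamma=1$, then the three traces induce Floer's exact triangle (\cite{BD} and \cite[Theorem 2.1]{Sca}; see also \cite[Section 3]{LY3}). For any values of the three $\ep$'s, we have
\[W(\beta,\gamma)\circ W(\alpha,\beta)\cong W(\alpha,\gamma)\#\cpb,\]
where $E$ is the union of the first cocore and the second core. The bundle on the left evaluates to $\ep_\alpha+\ep_\beta+\ep_\gamma$ on $E$. Hence it is the bundle of $W(\alpha,\gamma)$ plus this multiple of $E$.

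For $N=M$, the slopes $(\mu,\beta_m,\beta_{m+1})$ form a triad, and $W_m=W(\beta_m,\mu)$ and $W'_m=W(\mu,\beta_m)$. Suppose $K$ is null-homologous. Then $\bar S\cdot\bar S$ is $-m$ in $W_m$ and $m$ in $W'_m$. Denote the normalized series of these two cobordisms in the direction of $\bar S$ by
\[p^\ep_m(t):\bY_m^\ep\to\bY[[t]]\quad\text{and}\quad q_m^\ep(t):\bY\to\bY^\ep_m[[t]].\]
Let $f:\bY_m^\ep\to\bY_{m+1}^{\ep'}$ be induced by the trace. In both compositions below, the class $\bar S$ becomes $\bar S\pm E$ in the blow-up, as one sees by comparing self-intersections. Therefore
\begin{equation}\label{eq: blowup}
p_{m+1}^{\ep'}\circ f=\pm\tau_{\ep+\ep'}\,p_m^\ep\quad\text{and}\quad f\circ q_m^\ep=\pm\tau_{\ep+\ep'}\,q_{m+1}^{\ep'}.
\end{equation}
Floer's exact triangle reads
\begin{equation}\label{eq: floer}
\bY\xrightarrow{q_m^\ep(0)}\bY_m^\ep\xrightarrow{f}\bY_{m+1}^{\ep+1}\xrightarrow{p_{m+1}^{\ep+1}(0)}\bY.
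\end{equation}

\subsection{Algebraic lemmas}

\begin{lem}\label{lem: linear}
Suppose $P_0\xrightarrow{j}P_1\xrightarrow{\delta}P_2$ is an exact sequence of vector spaces with $\dim\ker j=\dim\cok\delta<\infty$. For any linear map $e$ defined on $P_1$, we have
\[\|e\circ j\|=\|(e,\delta)\|\quad\text{and}\quad j(\ker(e\circ j))=\ker(e,\delta).\]
\end{lem}
\begin{proof}
Both statements follow from the exact sequences
\begin{gather*}
0\to\ker j\to\ker(e\circ j)\to\ker(e,\delta)\to0,\\
0\to\cok(e\circ j)\to\cok(e,\delta)\to\cok\delta\to0.\qedhere
\end{gather*}
\end{proof}

Now suppose $K$ is null-homologous. Take any isomorphisms $\theta^\pm:H(B^\pm)\to\bY$ and define $v_s,h_s$ as in Theorem \ref{thm: main}. Identify $\bigoplus_s\bY$ with $\bY[T^{\pm1}]$, and write its elements as $w=\sum_sw_sT^s$. For $c\in\C\backslash\{0\}$, define
\[D_m(c):\bigoplus_sH(A_s)\to\bY[T^{\pm1}],\qquad z\mapsto\sum_s\big(v_s(z_s)T^s-c\,h_s(z_s)T^{s+m}\big).\]
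Let $\Lambda_s\subset\bY\oplus\bY$ be the image of $(v_s,h_s)$, and put
\[J_m(c)=\{w\in\bY[T^{\pm1}]\mid(w_s,c^{-1}w_{s+m})\in\Lambda_s\text{ for all }s\}.\]
By definition, we have a surjection
\begin{equation}\label{eq: onto J}
\ker D_m(c)\to J_m(c),\qquad z\mapsto\sum_sv_s(z_s)T^s.
\end{equation}

\begin{lem}\label{lem: cones}
We have the following.
\begin{enumerate}
\item The integers $\dim\ker D_m(c)-\dim J_m(c)$ and $\ind D_m(c)-m\dim\bY$ are independent of $m$, $c$ and $\theta^\pm$.
\item For $k\ge1$, $\sigma=\pm1$ and $w\in\bY[T^{\pm1}]$, we have $w\in J_m(c)$ if and only if $(1+\sigma T^k)w\in J_{m+k}(\sigma c)$.
\item The space $J_m(c)$ consists of those $w$ supported in $[-g,m+g]$ with $(w_s,c^{-1}w_{s+m})\in\Lambda_s$ for $|s|\le g$.
\item If $m\ge\max(1,2g-1)$, then $D_m(c)$ is surjective, and its kernel projects isomorphically onto the sum of the $H(A_s)$ with $\lfloor\frac{1-m}2\rfloor\le s\le\lfloor\frac{m-1}2\rfloor$.
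\end{enumerate}
\end{lem}
\begin{proof}
Since $\sut\mu$ is supported in $[-g,g]$, the map $v_s$ is an isomorphism for $s\ge g$ and is zero for $s<-g$. Likewise $h_s$ is an isomorphism for $s\le-g$ and is zero for $s>g$. This gives (3).

(1). The kernel of \eqref{eq: onto J} is $\bigoplus_s(\ker v_s\cap\ker h_s)$. For $b\ge g+|m|$, the map $D_m(c)$ sends $\bigoplus_{|s|>b}H(A_s)$ isomorphically onto the sum of the $\bY T^s$ with $s>b$ or $s<m-b$. Hence its kernel and cokernel are finite-dimensional, and
\[\ind D_m(c)=\sum_{|s|\le b}\dim H(A_s)-(2b+1-m)\dim\bY.\]

(2). If $z$ is a cycle of $A_s$, then $\pi^{-,s}(z)$ is a cycle of $A_{s+k}$, which is fixed by $\pi^{-,s+k}$ and killed by $\pi^{+,s+k}$. Together with the symmetric statement, this gives
\begin{equation}\label{eq: monotone}
(u,u')\in\Lambda_s\quad\Longrightarrow\quad(u,0)\in\Lambda_{s+k}\text{ and }(0,u')\in\Lambda_{s-k}.
\end{equation}
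For $w'=(1+\sigma T^k)w$ we have
\begin{equation}\label{eq: three terms}
(w'_s,\sigma c^{-1}w'_{s+m+k})=(w_s,c^{-1}w_{s+m})+\sigma(w_{s-k},0)+\sigma c^{-1}(0,w_{s+k+m}).
\end{equation}
If $w\in J_m(c)$, all three terms on the right lie in $\Lambda_s$. Conversely, suppose the left side lies in $\Lambda_s$ for all $s$. Since $w$ has finite support, increasing induction on $s$ and \eqref{eq: monotone} show that $w_s\in\im v_s$ for all $s$. Decreasing induction shows that $w_{s+m}\in\im h_s$ for all $s$. By \eqref{eq: monotone}, the last two terms of \eqref{eq: three terms} then lie in $\Lambda_s$, and hence so does the first.

(4). Put $l=\lfloor\frac{1-m}2\rfloor$. The stated range is $l\le s<l+m$, and we have $l-1\le-g$ and $l+m\ge g$. The map $D_m(c)$ sends $\bigoplus_{s\ge l+m}H(A_s)$ to $\bigoplus_{s\ge l+m}\bY T^s$ by a triangular matrix, with invertible diagonal entries $v_s$ and finitely many other entries. This is an isomorphism. In the same way, it sends $\bigoplus_{s<l}H(A_s)$ isomorphically onto $\bigoplus_{s<l+m}\bY T^s$. The claim follows.
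\end{proof}

\section{The formula for null-homologous knots}\label{sec: formula}

\subsection{The plan of the proof}
Suppose $K$ is null-homologous. We state three propositions here and postpone their proofs. Since $t$ and $e^{2t}$ are algebraically independent, the substitution $T=e^{2t}$ embeds $\C[t,T^{\pm1}]$ in $\C[[t]]$.

\begin{prop}\label{prop: expansion}
For all $m$ and $\ep$, the matrix entries of $e^{mt}p_m^\ep(t)$ and $e^{mt}q_m^\ep(t)$ lie in $\C[t,T^{\pm1}]$.
\end{prop}

This is the expansion \eqref{eq: expansion}. Its components $P_s(0)$ are obtained by applying the ring homomorphism
\begin{equation}\label{eq: ev}
\C[t,T^{\pm1}]\to\C[T^{\pm1}],\qquad t\mapsto0,\quad T\mapsto T.
\end{equation}
We collect them into the maps
\begin{align*}
\cP_m^\ep&:\bY_m^\ep\to\bY[T^{\pm1}],&\xi&\mapsto\sum_sI^\sharp(W_m,\ep,[s])(\xi)\,T^s,\\
\cQ_m^\ep&:\bY[T^{\pm1}]\to\bY_m^\ep,&w&\mapsto\sum_sI^\sharp(W'_m,\ep,[s])(w_s).
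\end{align*}
With $\sigma=(-1)^{\ep+\ep'}$, the relations \eqref{eq: blowup} become
\begin{equation}\label{eq: blowup 2}
\cP_{m+1}^{\ep'}\circ f=\pm\tfrac12(1+\sigma T)\,\cP_m^\ep\quad\text{and}\quad f\circ\cQ_m^\ep=\pm\tfrac12\,\cQ_{m+1}^{\ep'}\circ(1+\sigma T).
\end{equation}

\begin{prop}\label{prop: large}
There exist isomorphisms $\theta^\pm:H(B^\pm)\to\bY$ such that, for all sufficiently large $n$,
\[\im\cP_n^0=J_n(1)\quad\text{and}\quad\dim\bY_n=\|D_n(1)\|.\]
\end{prop}

We fix these isomorphisms for the rest of this section, and we write $D_m^\ep=D_m((-1)^\ep)$ and $J_m^\ep=J_m((-1)^\ep)$.

\begin{prop}\label{prop: composite}
For all $m$ and $\ep$, we have $\cQ_m^\ep\circ D_m^\ep=0$.
\end{prop}

\subsection{Lowering the surgery coefficient}
The next lemma uses only the first two propositions.

\begin{lem}\label{lem: descent}
For all $m$ and $\ep$, we have
\begin{enumerate}
\item[(a)] $\im\cP_m^\ep=J_m^\ep$;
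\item[(b)] $\dim\bY_m^\ep=\|D_m^\ep\|$;
\item[(c)] $\rk\cQ_m^\ep=\dim\cok D_m^\ep$;
\item[(d)] $\cP_m^\ep\circ\cQ_m^\ep=0$.
\end{enumerate}
\end{lem}
\begin{proof}
We first show that $\cQ_n^0=0$ for large $n$. By \eqref{eq: blowup 2}, the map $\cQ_n^0\circ(1-T)^n$ factors through $\cQ_0^\ep$, where $\ep\equiv n$. So it vanishes on $\bY T^s$ for all $s$ outside an interval that is independent of $n$. Suppose $\cQ_n^0\ne0$, and let $s_1\le s_2$ be the extreme indices on which it is non-zero. Then $\cQ_n^0\circ(1-T)^n$ is non-zero on both $\bY T^{s_1-n}$ and $\bY T^{s_2}$, which is impossible for large $n$.

Together with Proposition \ref{prop: large} and Lemma \ref{lem: cones}(4), this proves the lemma for $(m,\ep)=(n,0)$ with $n$ large and of either parity. It therefore suffices to pass from $(m+1,\ep+1)$ to $(m,\ep)$. We drop the superscripts and use the triangle \eqref{eq: floer}. Let $r$ be the rank of $p_{m+1}(0)$, which is the map $\cP_{m+1}$ followed by evaluation at $T=1$.

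By Lemma \ref{lem: cones}(2), the elements of $J_{m+1}$ that vanish at $T=1$ form the space $(1-T)J_m$. Hence $r=\dim J_{m+1}-\dim J_m$. By \eqref{eq: blowup 2} and exactness,
\[(1-T)\im\cP_m=\cP_{m+1}(\im f)=\cP_{m+1}(\ker p_{m+1}(0))=(1-T)J_m,\]
which proves (a). Lemma \ref{lem: cones}(1) now gives
\begin{equation}\label{eq: steps}
\dim\ker D_m=\dim\ker D_{m+1}-r,\qquad\dim\cok D_m=\dim\cok D_{m+1}+\dim\bY-r.
\end{equation}
Exactness gives $\dim\bY_m=\dim\bY_{m+1}+\dim\bY-2r$, and (b) follows.

The space $\ker f=\im q_m(0)$ has dimension $\dim\bY-r$ and lies in $\im\cQ_m$. Since $\cQ_{m+1}$ vanishes on $\bY T^s$ for large $s$, it has the same image as $\cQ_{m+1}\circ(1-T)$. Thus $f(\im\cQ_m)=\im\cQ_{m+1}$, and
\[\rk\cQ_m=\rk\cQ_{m+1}+\dim\bY-r.\]
Comparing this with \eqref{eq: steps} proves (c). Finally, (d) follows from
\[(1-T)\,\cP_m\circ\cQ_m=\pm2\,\cP_{m+1}\circ f\circ\cQ_m=\pm\cP_{m+1}\circ\cQ_{m+1}\circ(1-T)=0.\qedhere\]
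\end{proof}

\subsection{The exact triangles}

\begin{proof}[Proof of Theorem \ref{thm: main}(1) and (2)]
Proposition \ref{prop: composite} and Lemma \ref{lem: descent}(c) give $\ker\cQ_m^\ep=\im D_m^\ep$. By (b) and (c), the spaces $\cok\cQ_m^\ep$ and $\ker D_m^\ep$ have the same dimension. Both surject onto $J_m^\ep$: the first through $\cP_m^\ep$, by (a) and (d), and the second through \eqref{eq: onto J}. Choose an isomorphism between them that commutes with these surjections, and let $\rho$ be the composition
\[\bY_m^\ep\to\cok\cQ_m^\ep\cong\ker D_m^\ep\subset\bigoplus_sH(A_s).\]
The triangle is exact, and $v_s\circ\rho_s=I^\sharp(W_m,\ep,[s])$ by construction. The formula for $h_s\circ\rho_s$ follows from $D_m^\ep\circ\rho=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: conjecture}]
By Lemma \ref{lem: cones}(4), the components $\rho_s$ in the stated range define an isomorphism from $\bY_m$ to the direct sum. Take its inverse and apply Theorem \ref{thm: main}(2).
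\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: triangle}]
The map $\Psi$ is $\cP_{m+k}^0$ followed by reduction modulo $1+T^k$. By Lemma \ref{lem: descent}(a) and Lemma \ref{lem: cones}(2), its rank is $r=\dim J_{m+k}^0-\dim J_m^0$. Since $\|D\|=2\dim\ker D-\ind D$, Lemma \ref{lem: descent}(b) and Lemma \ref{lem: cones}(1) give
\[\dim\bY_m=\dim\bY_{m+k}+k\dim\bY-2r=\|\Psi\|.\]
Thus $\bY_m\cong\ker\Psi\oplus\cok\Psi$, which gives the triangle.
\end{proof}

\section{The formula for arbitrary knots}\label{sec: arbitrary}

\subsection{Localizing the bypass maps}
Let $K$ be any framed knot. By \eqref{eq: relations}, the sum $\mathbf\Gamma=\bigoplus_n\sut n$ is a module over $\C[x,y]$, graded by $n$. Define
\[\bH_n^+=\mathbf\Gamma[y^{-1}]_n,\qquad\bH_n^-=\mathbf\Gamma[x^{-1}]_n,\qquad\bH_n^\infty=\mathbf\Gamma[(xy)^{-1}]_n.\]
Thus $\bH_n^+$ is the direct limit of $\sut n\xrightarrow{y}\sut{n+1}\xrightarrow{y}\cdots$. Direct limits are exact, so Lemma \ref{lem: facts}(1) and \eqref{eq: relations} give an exact triangle
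\begin{equation}\label{eq: limit}
\bH_n^+\xrightarrow{x}\bH_{n+1}^+\xrightarrow{a_+}\sut\mu\xrightarrow{b_+}\bH_n^+,
\end{equation}
and a similar one for $\bH_n^-$. Consider the \v Cech complex
\begin{equation}\label{eq: cech}
\sut n\xrightarrow{j_n}\bH_n^+\oplus\bH_n^-\xrightarrow{\delta_n}\bH_n^\infty,\qquad j_n(w)=(w,w),\quad\delta_n(u,u')=u'-u.
\end{equation}

\begin{lem}\label{lem: cech}
The module $\bigoplus_{n\ge0}\sut n$ is finitely generated. For every $n\in\Z$, we have
\[\im j_n=\ker\delta_n\quad\text{and}\quad\dim\ker j_n=\dim\cok\delta_n.\]
If $K$ is null-homologous, the last equality holds in each grading.
\end{lem}
\begin{proof}
Since $a_+y=a_+$, the subspaces $a_+(\sut n)\subset\sut\mu$ increase with $n$, so they stabilize. Since $\ker a_+=\im x$, it follows that $\sut{n+1}=x\sut n+y\sut n$ for large $n$. This proves finite generation. By Serre's theorems on coherent sheaves on $\mathbb P^1$ \cite{Ser}, the sequence \eqref{eq: cech} is short exact for large $n$. We proceed by decreasing induction, assuming the lemma for $n+1$.

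We first observe the following.
\begin{itemize}
\item[$(*)$] If $z\in\bH_n^+\oplus\bH_n^-$ and $xz=j_{n+1}(w)$, then there is $w'\in\sut n$ with $xw'=w$ and $j_n(w')=z$.
\end{itemize}
Indeed, \eqref{eq: limit} gives $a_+(w)=0$, so $w=xw''$ for some $w''\in\sut n$. Then $z-j_n(w'')$ is killed by $x$. Its second component is therefore zero, and its first component is $b_+(\xi)$ for some $\xi\in\sut\mu$. Since $xb_+=0$, the element $w'=w''+b_+(\xi)$ has the required properties.

If $z\in\ker\delta_n$, then $xz\in\ker\delta_{n+1}=\im j_{n+1}$, and $(*)$ shows that $z\in\im j_n$. This proves the first equality.

Taking $z=0$ in $(*)$ shows that $x:\ker j_n\to\ker j_{n+1}$ is surjective. Its kernel consists of the elements $b_+(\xi)\in\sut n$ that vanish in $\bH_n^+$. By \eqref{eq: limit} and Lemma \ref{lem: facts}(1), the map $b_+$ identifies this kernel with
\begin{equation}\label{eq: quotient}
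a_+(\bH_{n+1}^+)/a_+(\sut{n+1}).
\end{equation}
The map $x:\cok\delta_n\to\cok\delta_{n+1}$ is also surjective, since $x:\bH_n^\infty\to\bH_{n+1}^\infty$ is invertible. Multiplication by $x$ identifies its kernel with
\[\frac{\im\delta_{n+1}}{\delta_{n+1}(x\bH_n^+\oplus\bH_{n+1}^-)}\cong\frac{\bH_{n+1}^+\oplus\bH_{n+1}^-}{(x\bH_n^+\oplus\bH_{n+1}^-)+\im j_{n+1}},\]
and $a_+$ identifies the right side with \eqref{eq: quotient}. This proves the second equality. If $K$ is null-homologous, grading $i$ of \eqref{eq: quotient} corresponds to grading $i+(n+1)/2$ in both kernels, by Lemma \ref{lem: facts}(4) and (5).
\end{proof}

\subsection{Comparison with bent complexes}\label{subsec: cone}
Write $\bH^\pm=\bH_1^\pm$ and $\bH^\infty=\bH_1^\infty$, and put $U=x/y$ and $V=y/x$. Then $\bH^+$ and $\bH^-$ are finitely generated modules over $\C[U]$ and $\C[V]$, and both localize to $\bH^\infty$. Let $\cT$ be the torsion submodule of $\bH^\infty$. It is finite-dimensional. If $K$ is rationally null-homologous, then $\cT=0$, because $U$ acts on $\bH^\infty$ invertibly and with non-zero degree.

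Let $\cT^\pm\subset\bH^\pm$ consist of the elements killed by a polynomial with non-zero constant term. Localization maps $\cT^\pm$ isomorphically onto $\cT$. The variable acts invertibly on $\cT^\pm$, so $a_\pm(\cT^\pm)=0$. Put $\oH^\pm=\bH^\pm/\cT^\pm$ and $\oH^\infty=\bH^\infty/\cT$. Also put
\[\mathcal C^+=\Big(\sut\mu[U],\sum_rU^rd_{r,+}\Big)\quad\text{and}\quad\mathcal C^-=\Big(\sut\mu[V],\sum_rV^rd_{r,-}\Big).\]

\begin{lem}\label{lem: lift}
There are module isomorphisms $\phi^\pm:H(\mathcal C^\pm)\to\oH^\pm$ such that $a_\pm\circ\phi^\pm$ is induced by setting the variable to zero. They are homogeneous when $K$ is rationally null-homologous.
\end{lem}
\begin{proof}
We treat $\phi^+$. The maps $\sut n\to\bH_n^+$ form a morphism of exact couples that is the identity on $\sut\mu$, so the two couples have the same spectral sequence. Identifying each $\bH_n^+$ with $\bH^+$ by a power of $y$, we obtain
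\[\mathsf B_r=a_+(\ker U^r)\quad\text{and}\quad\mathsf Z_r=b_+^{-1}(U^r\bH^+).\]
The intersection of all $U^r\bH^+$ is $\cT^+$, and it meets $\im b_+=\ker U$ trivially. Hence $\mathsf Z_\infty=\ker b_+=a_+(\bH^+)$, and $a_+$ identifies $\oH^+/U\oH^+$ with $\mathsf Z_\infty$.

Choose subspaces $N_r$ and $N_\infty$ of $\oH^+$, graded when $\oH^+$ is, such that
\[\oH^+=N_\infty[U]\oplus\bigoplus_{r\ge1}N_r[U]/U^r.\]
Then $a_+$ maps $N_\infty\oplus\bigoplus_rN_r$ isomorphically onto $\mathsf Z_\infty$, and it maps $N_1\oplus\dots\oplus N_r$ onto $\mathsf B_r$. Its inverse therefore sends $\mathsf B'_r$ into $\ker U^r$, and so extends to a module map
\[\phi^+:H(\mathcal C^+)=\mathsf E[U]\oplus\bigoplus_{r\ge1}\mathsf B'_r[U]/U^r\to\oH^+.\]
This map is surjective. The two finitely generated modules are abstractly isomorphic, since $\dim\mathsf B'_r=\dim N_r$ and $\dim\mathsf E=\dim N_\infty$. Hence $\phi^+$ is an isomorphism.
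\end{proof}

Inverting the variables gives isomorphisms $\phi^\pm:H(\mathcal B^\pm)\to\oH^\infty$. Define $\Xi=(\phi^-)^{-1}\circ\phi^+$.

\begin{prop}\label{prop: cone}
For $m\in\Z$ and $c\neq0$, consider the maps
\[a_+-ca_-:\sut{m+1}\to\sut\mu\quad\text{and}\quad\Delta=\pi^--cV^m\circ\Xi\circ\pi^+:H(\mathcal A)\to H(\mathcal B^-).\]
Then $\|a_+-ca_-\|=\dim\cT+\|\Delta\|$. If $\cT=0$, then $x^{-m}:\sut{m+1}\to\bH^\infty$ maps $\ker(a_+-ca_-)$ onto $\phi^-\pi^-(\ker\Delta)$.
\end{prop}
\begin{proof}
Identify $\bH^+\oplus\bH^-$ with $\bH_{m+1}^+\oplus\bH_{m+1}^-$ by $(u,u')\mapsto(cy^mu,x^mu')$, and identify $\bH^\infty$ with $\bH_{m+1}^\infty$ by $x^m$. Then $\delta_{m+1}$ becomes $\delta$, and $a_+-ca_-$ becomes $c\,e\circ j_{m+1}$, where
\[\delta(u,u')=u'-cV^mu\quad\text{and}\quad e(u,u')=a_+(u)-a_-(u').\]
By Lemmas \ref{lem: cech} and \ref{lem: linear}, we have $\|a_+-ca_-\|=\|(e,\delta)\|$.

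The map $(e,\delta)$ sends $\cT^+\oplus\cT^-$ onto $0\oplus\cT$, with kernel isomorphic to $\cT$. Let $\bar e$ and $\bar\delta$ be the maps induced on the quotients. By the snake lemma, $\|(e,\delta)\|=\dim\cT+\|(\bar e,\bar\delta)\|$.

There is a short exact sequence of complexes $0\to\mathcal A\to\mathcal C^+\oplus\mathcal C^-\to\sut\mu\to0$, in which $\sut\mu$ has zero differential. By Lemma \ref{lem: lift}, it gives an exact triangle
\[H(\mathcal A)\xrightarrow{j}\oH^+\oplus\oH^-\xrightarrow{\bar e}\sut\mu\longrightarrow H(\mathcal A),\]
and $\bar\delta\circ j=\phi^-\circ\Delta$. Lemma \ref{lem: linear}, with the roles of the two maps exchanged, gives $\|(\bar e,\bar\delta)\|=\|\Delta\|$.

Finally, if $\cT=0$, the same two applications of Lemma \ref{lem: linear} show that both spaces in the last assertion are the image of $\ker(e,\delta)$ under $(u,u')\mapsto u'\in\bH^\infty$.
\end{proof}

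\begin{proof}[Proof of Theorem \ref{thm: arbitrary}]
By Lemma \ref{lem: facts}(3), $\dim\bY_m=\|a_+-c_ma_-\|$. Suppose $[\beta_m]\ne0$ in $H_1(M;\mathbb Q)$. Then the dual knot is rationally null-homologous. By Lemma \ref{lem: facts}(4) for that knot, the maps $a_\pm:\sut{m+1}\to\sut\mu$ are homogeneous of different degrees. Rescaling the graded pieces, as in \cite[Lemma 2.24]{LY1}, shows that $\|a_+-ca_-\|$ is independent of $c\ne0$.

The kernel of $H_1(\partial M;\mathbb Q)\to H_1(M;\mathbb Q)$ is a line, so at most one $m$ remains. If there is one, replace $\Xi$ by $c_m\Xi$ for that $m$. Proposition \ref{prop: cone} now gives the formula for all $m$.
\end{proof}

We record what the argument gives for null-homologous knots. Let $\pr_i$ denote the projection onto grading $i$.

\begin{cor}\label{cor: preliminary}
Suppose $K$ is null-homologous. There are isomorphisms $\theta^\pm:H(B^\pm)\to\bY$ such that, for every $m$, we have $\dim\bY_m=\|D_m(c_m)\|$ and
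\[\Big\{\sum_sF\circ\pr_{s-m/2}\circ\,G(\xi)\,T^s\ \Big|\ \xi\in\bY_m\Big\}=J_m(c_m).\]
\end{cor}
\begin{proof}
Here $U$ and $V$ have degrees $-1$ and $1$, and $a_\pm:\bH^\pm\to\sut\mu$ preserve the grading. The degree $s$ parts of $\mathcal A$, $\mathcal B^\pm$ and $\pi^\pm$ are $A_s$, $B^\pm$ and $\pi^{\pm,s}$. By \eqref{eq: F}, the map $F$ extends to $\bH^\infty$ and satisfies $F\circ V=F$. The degree $s$ part of $\bH^\infty$ is the direct limit of the spaces $(\sut{2k+1},s)$, so $F$ maps it isomorphically onto $\bY$ by Lemma \ref{lem: facts}(5).

Thus $F$ identifies $\bH^\infty$ with $\bY[T^{\pm1}]$ and $V$ with $T$, and the isomorphisms $\theta^\pm=F\circ\phi^\pm$ on the degree $s$ parts are independent of $s$. The map $\Delta$ becomes $D_m(c)$. Since $x^{-m}$ has degree $m/2$ and $\im G=\ker(a_+-c_ma_-)$, the corollary follows from Proposition \ref{prop: cone} and \eqref{eq: onto J}.
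\end{proof}

\section{Surgery traces and the grading}\label{sec: traces}

In this section we prove Propositions \ref{prop: expansion} and \ref{prop: large}. The knot $K$ is null-homologous.

\subsection{Factoring the Donaldson series}\label{subsec: factor}
Fix $n\ge0$. The grading on $\sut{n+1}$ is defined using a closure $\bar M=M\cup C$ in which $\partial S$ bounds a surface $S_C\subset C$ \cite[Section 3]{Li}. Put $\Sigma=S\cup S_C$. Then $(\sut{n+1},i)$ is the generalized $2i$-eigenspace of an operator $\mathsf m$ that differs from $\bmu(\Sigma)$ by a constant. The constant accounts for a possible stabilization of $S$, and it is zero for $n=0$.

This construction depends only on the curves $\Gamma_{n+1}$ and $\partial S$ on the torus $\partial M$. So we use the same $C$, $S_C$, $R$, $\omega$ and the same constant for all null-homologous knots. We may assume that $g(R)\ge2$ and that $C$ contains a torus meeting $\omega$ once. To arrange this, add to the auxiliary surface a handle on which the gluing map is the identity, and place the marking curve $\eta\subset\omega$ of \cite{BSN} in that handle.

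\begin{lem}\label{lem: factor}
For each $n\ge0$ and $\ep\in\Z_2$, there is a series $\varphi\in\C[[t]]$ with $\varphi(0)\ne0$, independent of $(Y,K)$, with the following property. For each $(Y,K)$, there are a linear map $G^\ep:\bY_n^\ep\to\sut{n+1}$ and an automorphism $\kappa$ of $\bY$ such that
\[\kappa\circ F\circ e^{t\mathsf m}\circ G^\ep=\varphi(t)\,p_n^\ep(t).\]
Moreover, $G^0$ equals $G$ up to an automorphism of $\bY_n$.
\end{lem}
\begin{proof}
Let $X$ be the composition of the two cobordisms in \eqref{eq: FG}. It is obtained from $\bar M\times I$ by attaching $2$-handles along $\beta_n\subset\partial M\times\{0\}$ and $\mu\subset\partial M\times\{1\}$, with the surface framings. Each of these handles is a thickened $3$-dimensional $2$-handle attached to $\partial M\times I$. Since $\beta_n$ and $\mu$ meet once, the union of $\partial M\times I$ with the two $3$-dimensional handles is a copy of $S^2\times I$, which separates $X$.

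Cut $X$ along it and glue $B^3\times I$ to both sides. On one side we obtain $M\times I$ with a $4$-ball attached along a thickened Heegaard torus, whose compressing curves are $\beta_n$ and $\mu$. This is $W_n$, and the core of $B^3\times I$ is parallel to a product arc in $\partial M\times I$. On the other side we obtain the trace $L:C(\beta_n)\to C(\mu)$. Hence
\[X=W_n\natural L\quad\text{and}\quad[\Sigma]=[\bar S]+[\bar S_C],\]
where $\bar S_C$ is $S_C$ capped off in $L$.

If $\ep=0$, the bundle on $X$ is dual to $\omega\times I$. If $\ep=1$, take an annulus $\mu\times[-1,1]\subset\bar M$ transverse to $\partial M$, and push its interior slightly into $X$ from the incoming end. Add it to $\omega\times I$. Its boundary circles are isotopic to the cores of the fillings in $M(\beta_n)$ and $C(\beta_n)$. It meets $S^2\times I$ in a circle, which bounds there. So it is homologous to the union of the chains in $W_n$ and $L$ described in Section \ref{subsec: cobordisms}. In both cases, the bundle on the second half of $X$ is the one that defines $F$.

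The boundary orientations of $C$ and $M$ are opposite, so $(\beta_{n+1},\beta_n,\mu)$ is a triad for $C$. A suture is parallel in $C$ to a non-separating curve on $R$. Hence $R$ compresses in $C(\beta_{n+1})$ to a surface of genus $g(R)-1$, and $I(C(\beta_{n+1})|R)=0$ for either choice of bundle. By Floer's triangle, $L$ induces an isomorphism
\[I(C(\beta_n)|R)\to I(C(\mu)|R)\]
for both values of $\ep$. The target is one-dimensional, because $C(\mu)$ is a closure of the punctured $3$-sphere. So on these eigenspaces, the normalized series of $L$ in the direction of $\bar S_C$ is a scalar series with non-zero constant term.

By Lemma \ref{lem: kunneth}, the groups at the two ends of $X$ are identified with $\bY_n^\ep$ and $\bY$. Let $G^\ep$ be induced by the first half of $X$. The second half induces $\kappa\circ F$ for some automorphism $\kappa$. Since $\Sigma\cdot\Sigma=0$, the normalized series of $X$ in the direction of $\Sigma$ is $\kappa\circ F\circ e^{t\bmu(\Sigma)}\circ G^\ep$. By Lemma \ref{lem: kunneth}, it is also $\pm p_n^\ep$ times the series of $L$. Absorb the sign into $\kappa$, and absorb the scalar series $e^{t(\mathsf m-\bmu(\Sigma))}$ into $\varphi$.
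\end{proof}

\subsection{The unknot}

\begin{lem}\label{lem: constant}
Suppose $n$ is large, and either $\ep=0$ or $n$ is odd. Then $\varphi$ is constant.
\end{lem}
\begin{proof}
We may take $K$ to be the unknot in $S^3$, so that $\bY=\C$. Let
\[\mathcal J_n^\ep=e^{nt}\,p_n^\ep(\bY_n^\ep)\subset\C[[t]].\]
Since $W_1=(S^3\times I)\#\cpb$ with $\bar S=\pm E$, the space $\mathcal J_1^\ep$ is spanned by $1+(-1)^\ep T$. By \eqref{eq: blowup},
\begin{equation}\label{eq: unknot}
(1+T)^{n-b}(1-T)^b\in\mathcal J_n^\ep\quad\text{whenever }0\le b\le n\text{ and }b\equiv\ep\pmod 2.
\end{equation}
By Lemma \ref{lem: facts}(5), the space $\sut{n+1}$ is one-dimensional in each of the gradings $-n/2,\dots,n/2$ and is zero otherwise. So $\mathsf m$ is diagonalizable, and by Lemma \ref{lem: factor} the space $\varphi\mathcal J_n^\ep$ consists of polynomials in $T$ of degree at most $n$.

\textbf{Case 1.} $n\equiv\ep$. Take $b=n$ in \eqref{eq: unknot}. Then $\varphi\cdot(1-T)^n$ is a polynomial of degree at most $n$. It vanishes to order $n$ at $T=1$, because $\varphi$ is a power series in $t$. Hence $\varphi$ is constant.

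\textbf{Case 2.} $\ep=0$ and $n$ is odd. Taking $b=n-1$, we find in the same way that
\[\varphi=\frac{c'+c''T}{1+T}\]
for some scalars $c',c''$. By Corollary \ref{cor: preliminary} and Lemma \ref{lem: cones}(3) with $g=0$, the space $\varphi\mathcal J_n^0$ contains $T$, and it contains $1+cT^n$ for some $c\ne0$. By \eqref{eq: blowup}, we have $(1+T)\mathcal J_n^0\subset\mathcal J_{n+1}^0$. By Case 1, the latter space consists of polynomials of degree at most $n+1$. Therefore
\[\frac{(1+T)^2(1+cT^n)}{c'+c''T}\quad\text{and}\quad\frac{(1+T)^2\,T}{c'+c''T}\]
are such polynomials. The first forces $c'\ne0$ and $c''\ne0$, and then the second forces $c'=c''$.
\end{proof}

\subsection{Large surgeries}

\begin{proof}[Proof of Proposition \ref{prop: expansion}]
Take a large odd $n>m$. On $(\sut{n+1},s-n/2)$, the operator $e^{nt}e^{t\mathsf m}$ is $T^s$ times a polynomial in $t$. By Lemmas \ref{lem: factor} and \ref{lem: constant}, the proposition holds for $p_n^0$ and $p_n^1$. Applying \eqref{eq: blowup} repeatedly, we see that
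\[(1+T)^{n-m}e^{mt}p_m^\ep\quad\text{and}\quad(1-T)^{n-m}e^{mt}p_m^\ep\]
both have entries in $\C[t,T^{\pm1}]$. The two factors generate the unit ideal, so the same holds for $e^{mt}p_m^\ep$.

When $W'_m$ is turned around, it becomes the cobordism $W_{-m}$ of the mirror knot. Hence $q_m^\ep(t)$ is the transpose of $p_{-m}^\ep(\pm t)$ for that knot, and the statement for $q_m^\ep$ follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: large}]
Start with the isomorphisms $\theta^\pm$ of Corollary \ref{cor: preliminary}, and let $n\ge2g+2$ be large. By Lemmas \ref{lem: factor} and \ref{lem: constant}, there is an automorphism $\kappa_n$ of $\bY$ such that
\[I^\sharp(W_n,[s])=\kappa_n\circ F\circ\pr_{s-n/2}\circ\,G^0\quad\text{for all }s.\]
Hence $\im\cP_n^0=\kappa_nJ_n(c_n)$. By Lemma \ref{lem: cones}(3), this space consists of those $w$ supported in $[-g,n+g]$ such that, for $|s|\le g$, the pair $(w_s,w_{s+n})$ lies in
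\[\Lambda_s^n=(\kappa_n\oplus c_n\kappa_n)(\Lambda_s).\]

Let $|s|\le g$ and $(u,u')\in\Lambda_s^n$. Then $w=uT^s+u'T^{s+n}$ lies in $\im\cP_n^0$, so $(1+T)w$ lies in $\im\cP_{n+1}^0$ by \eqref{eq: blowup 2}. The coefficients of $T^s$ and $T^{s+n+1}$ in $(1+T)w$ are $u$ and $u'$. Thus $\Lambda_s^n\subset\Lambda_s^{n+1}$. These spaces have the same dimension, so they are equal.

Now fix one large $n$ and replace $(\theta^-,\theta^+)$ by $(\kappa_n\theta^-,c_n\kappa_n\theta^+)$. This replaces $\Lambda_s$ by $\Lambda_s^n$, so $\im\cP_{n'}^0=J_{n'}(1)$ for every $n'\ge n$. Finally, $\|D_{n'}(c)\|=\ind D_{n'}(c)$ is independent of $c$ and $\theta^\pm$, by Lemma \ref{lem: cones}(1) and (4). So the dimension formula follows from Corollary \ref{cor: preliminary}.
\end{proof}

\section{The remaining exactness and the zero surgery}\label{sec: last}

\subsection{Composing two traces}

\begin{proof}[Proof of Proposition \ref{prop: composite}]
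For the unknot, $\Lambda_0$ is a line in $\C^2$. It is the diagonal, because $(1+T)^n\in J_n(1)$ by \eqref{eq: unknot} and Proposition \ref{prop: large}. By Lemma \ref{lem: descent}(a), for $k\ge1$, every element $w$ of $\im\cP_k^\ep$ for the unknot satisfies
\begin{equation}\label{eq: ends}
w_0=(-1)^\ep w_k.
\end{equation}
This condition is preserved by the substitution $w(T)\mapsto T^kw(T^{-1})$, which corresponds to $t\mapsto-t$.

Return to $K$. Take $n$ large, put $k=n-m$, and consider $X=W'_m\circ W_n$, with the trivial bundle on $W_n$. The first cocore and the second core form a sphere of square $-k$. Up to sign, its class $\Sigma$ is the difference of the two capped Seifert surfaces. So the normalized series of $X$ in the direction of $\Sigma$ is $q_m^\ep(-t)\circ p_n^0(t)$.

The second handle is attached along $K\subset-Y$, and we may isotope $K$ to a copy of $\beta_n$ in $M$. In $M(\beta_n)$ this curve bounds a disk, and the framing of the handle is $-k$ relative to the disk. We attach this handle first. Then $X$ begins with the sum of $M(\beta_n)\times I$ and the cobordism $W'_{-k}$ of the unknot. The latter carries the bundle given by $\ep$, and its sphere represents $\pm\Sigma$.

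By Lemma \ref{lem: kunneth}, every matrix entry of $q_m^\ep(-t)\circ p_n^0(t)$ is a linear combination of the entries of $q_{-k}^\ep(\pm t)$ for the unknot. By transposition, these are the entries of $p_k^\ep(\pm t)$ for the unknot. Multiply by $e^{kt}$ and apply the ring homomorphism \eqref{eq: ev}. We conclude that the Laurent polynomial
\[\sum_{j,l}I^\sharp(W'_m,\ep,[j])\circ I^\sharp(W_n,[l])\,T^{l-j}\]
satisfies \eqref{eq: ends}.

Fix $s$ and $z\in H(A_s)$, and put $u=v_s(z)$ and $u'=h_s(z)$. For $n>|s|+g$, we have $(u',0)\in\Lambda_{s+n}$ and $(0,u)\in\Lambda_{s-n}$. Hence $uT^s+u'T^{s+n}\in J_n(1)$, and this element is $\cP_n^0(\xi)$ for some $\xi$. Evaluating the polynomial above on $\xi$ and comparing the coefficients of $T^0$ and $T^k$ gives
\[\cQ_m^\ep(uT^s+u'T^{s+n})=(-1)^\ep\,\cQ_m^\ep(uT^{s-k}+u'T^{s+m}).\]
For large $n$, the map $\cQ_m^\ep$ vanishes on $\bY T^{s+n}$ and on $\bY T^{s-k}$. What remains is $\cQ_m^\ep(D_m^\ep(z))=0$.
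\end{proof}

\subsection{The grading on the zero surgery}

\begin{proof}[Proof of Theorem \ref{thm: main}(3)]
Let $\bY_{0,s}$ be the generalized $2s$-eigenspace of $\bmu(\bar S)$ on $\bY_0$. Use the closure of Section \ref{subsec: factor} with $n=0$. The curve $\beta_0=\lambda$ can be pushed off $\Sigma$. Hence $\bmu(\Sigma)$ acts on the surgery triangle
\[\bY_0\xrightarrow{G^0}\sut1\xrightarrow{a_+-c_0a_-}\sut\mu\longrightarrow\bY_0,\]
and it defines the gradings of $\sut1$ and $\sut\mu$. In $M(\lambda)\#C(\lambda)$ we have $[\Sigma]=[\bar S]+[\bar S_C]$. By Lemma \ref{lem: kunneth}, $\bmu(\Sigma)$ acts on $\bY_0$ as $\bmu(\bar S)$ plus a scalar that is independent of $K$. For the unknot, $\bmu(\bar S)$ and $\bmu(\Sigma)$ are both nilpotent on $\bY_0\neq0$, so the scalar is zero. Thus the triangle splits along the gradings.

Let $v'_s,h'_s$ be the maps given by the isomorphisms of Corollary \ref{cor: preliminary}. For $m=0$, the proof of Proposition \ref{prop: cone} applies in each grading, by the last assertion of Lemma \ref{lem: cech}. Therefore
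\[\dim\bY_{0,s}=\|v'_s-c_0h'_s\|.\]
It remains to show that $v'_s-c_0h'_s$ and $v_s-h_s$ have kernels of the same dimension. Both kernels contain $\ker\pi^{-,s}\cap\ker\pi^{+,s}\subset H(A_s)$. By \eqref{eq: onto J}, Corollary \ref{cor: preliminary} and Lemma \ref{lem: descent}(a), their quotients by this subspace have dimensions
\[\rk(F\circ\pr_s\circ\,G^0)\quad\text{and}\quad\rk I^\sharp(W_0,[s]),\]
respectively. The map $G^0$ preserves the grading, so Lemma \ref{lem: factor} at $t=0$ shows that the first number is the rank of $I^\sharp(W_0)$ on $\bY_{0,s}$. So is the second, because $p_0^0(t)=I^\sharp(W_0)\circ e^{t\bmu(\bar S)}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BSN} J. A. Baldwin and S. Sivek, \emph{Naturality in sutured monopole and instanton homology}, J. Differential Geom. \textbf{100} (2015).

\bibitem{BSI} J. A. Baldwin and S. Sivek, \emph{Instanton Floer homology and contact structures}, Selecta Math. \textbf{22} (2016).

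\bibitem{BSC1} J. A. Baldwin and S. Sivek, \emph{Framed instanton homology and concordance}, J. Topol. \textbf{14} (2021).

\bibitem{BSC2} J. A. Baldwin and S. Sivek, \emph{Framed instanton homology and concordance, II}, arXiv:2206.11531.

\bibitem{BSK} J. A. Baldwin and S. Sivek, \emph{Khovanov homology detects the trefoils}, Duke Math. J. \textbf{171} (2022).

\bibitem{BSL} J. A. Baldwin and S. Sivek, \emph{Instantons and L-space surgeries}, J. Eur. Math. Soc. \textbf{25} (2023), arXiv:1910.13374.

\bibitem{BD} P. J. Braam and S. K. Donaldson, \emph{Floer's work on instanton homology, knots and surgery}, The Floer memorial volume, Progr. Math. 133, Birkh\"auser, 1995.

\bibitem{FS} R. Fintushel and R. J. Stern, \emph{The blowup formula for Donaldson invariants}, Ann. of Math. \textbf{143} (1996).

\bibitem{HRW} J. Hanselman, J. Rasmussen, and L. Watson, \emph{Bordered Floer homology for manifolds with torus boundary via immersed curves}, J. Amer. Math. Soc. \textbf{37} (2024).

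\bibitem{KM10} P. B. Kronheimer and T. S. Mrowka, \emph{Knots, sutures, and excision}, J. Differential Geom. \textbf{84} (2010).

\bibitem{KM11} P. B. Kronheimer and T. S. Mrowka, \emph{Knot homology groups from instantons}, J. Topol. \textbf{4} (2011).

\bibitem{LP} Y. Lekili and A. Polishchuk, \emph{Auslander orders over nodal stacky curves and partially wrapped Fukaya categories}, J. Topol. \textbf{11} (2018).

\bibitem{Li} Z. Li, \emph{Knot homologies in monopole and instanton theories via sutures}, arXiv:1901.06679.

\bibitem{LYlarge} Z. Li and F. Ye, \emph{$SU(2)$ representations and a large surgery formula}, arXiv:2107.11005.

\bibitem{LY1} Z. Li and F. Ye, \emph{Knot surgery formulae for instanton Floer homology I: the main theorem}, arXiv:2206.10077.

\bibitem{LY2} Z. Li and F. Ye, \emph{Knot surgery formulae for instanton Floer homology II: applications}, arXiv:2209.11018.

\bibitem{LY3} Z. Li and F. Ye, \emph{Instanton dimensions of knot surgeries over arbitrary fields}, arXiv:2511.17877.

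\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o, \emph{Knot Floer homology and integer surgeries}, Algebr. Geom. Topol. \textbf{8} (2008).

\bibitem{Sca} C. Scaduto, \emph{Instantons and odd Khovanov homology}, J. Topol. \textbf{8} (2015).

\bibitem{Ser} J.-P. Serre, \emph{Faisceaux alg\'ebriques coh\'erents}, Ann. of Math. \textbf{61} (1955).

\bibitem{Zem} I. Zemke, \emph{A general Heegaard Floer surgery formula}, arXiv:2308.15658.

\bibitem{Iso} \emph{Sutured instanton homology is isomorphic to sutured Heegaard Floer homology}, preprint (2026), arXiv:2612.38353.

\end{thebibliography}

\end{document}
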